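\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathrm K}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\Cpt}{\mathcal K}
\newcommand{\Prop}{\mathcal P}
\newcommand{\E}{\mathcal E}
\newcommand{\Flags}{\mathcal B}
\newcommand{\Cu}{\mathcal O}
\newcommand{\bD}{\mathbf D}
\newcommand{\bR}{\mathbf R}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\wdg}{{\wedge}^*}
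\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Sec}{Sec}

\title{Cluster Expansion in KK-Theory\\ and the Baum--Connes Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper has two aims. The first is to prove the Baum--Connes conjecture for a new class of actions, among them actions of all connected Lie groups, and for a new class of discrete groups. The second is to show that the conjecture for a discrete group is equivalent to two statements that look much more special. Both come from one inclusion--exclusion formula in Kasparov's equivariant $\KK$-theory \cite{Kas}, valid for every locally compact group.

Let $G$ be a connected reductive Lie group. Block and Higson \cite{BH} showed that the conjecture for $G$ with coefficients in spaces \cite{BCH} would carry the Weyl character formula over from compact groups to $G$. The conjecture is known when the space is a point \cite{CEN}, when the action is amenable or a-T-menable \cite{Tu}, and for $G/\Gamma$ when $\Gamma$ is a cocompact lattice with rapid decay \cite{Laf02}. For general actions of a group such as $SL(3,\R)$ it is open, and Lafforgue's strong property (T) obstructs the known methods \cite{Laf10}.

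Even Bernoulli shifts have been out of reach. Their $\K$-theory has been computed by Cuntz, Echterhoff and Li \cite{CEL}, by Li \cite{Li}, and by Chakraborty, Echterhoff, Kranz and Nishikawa \cite{CEKN}. In each case a $\KK$-class is constructed and checked on finite subgroups, and the conjecture with coefficients is then \emph{assumed}. We shall proceed in the opposite direction: we shall invert such a class by hand, and deduce cases of the conjecture.

Here are the results. Let $G$ be a locally compact group acting on a space $S$. Let $Y$ be a closed invariant family of uniformly separated subsets of $S$ that contains every subset of each of its members. Let $Y_k$ be the space of its $k$-point members. We shall prove in Theorem~\ref{thm-cluster} that
\begin{equation}\label{eq-intro}
C(Y)\;\cong\;\bigoplus_{k\ge 0}C_0(Y_k)\qquad\text{in $\KK_G$-theory.}
\end{equation}
By analogy with statistical mechanics we call this the \emph{cluster expansion}. The space $Y_0$ is a point, and if $S$ is proper then so are all the other $Y_k$. It follows that \emph{every connected Lie group satisfies the conjecture with coefficients in $C(Y)$}. It also follows that once the empty configuration is removed, the Weyl character formula of \cite{BH} holds over $Y$ in Kasparov's own theory, with no hypothesis (Section~\ref{sec-lie}). These actions are far from amenable. For instance $Y$ may be the space of all $r$-separated subsets of $G$, which contains $G/\Gamma$ for any given cocompact lattice $\Gamma$ when $r$ is small.

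Now let $\Gamma$ be any countable group and let $D$ be any nonzero separable unital $C^*$-algebra. Using \eqref{eq-intro} we shall prove in Theorem~\ref{thm-bernoulli} that the unit map
\[
\C\longrightarrow D^{\otimes\Gamma}
\]
into the Bernoulli shift is an equivalence modulo proper algebras. This theorem has the following consequences.
\begin{enumerate}
\item If $H$ is a-T-menable, then \emph{the wreath product $H\wr\Gamma$ satisfies the conjecture without coefficients if and only if $\Gamma$ does} (Theorem~\ref{thm-wreath}). So the conjecture holds for $\Z\wr\Gamma$ and $(\Z/2)\wr\Gamma$ when $\Gamma$ is a cocompact lattice in $SL(3,\R)$.
\item The Bernoulli shift on the Cuntz algebra $\Cu_2$ is the cone of the Dirac morphism of Meyer and Nest \cite{MN}. So \emph{$\Gamma$ satisfies the conjecture with coefficients in $A$ if and only if}
\[
\K_*\bigl(C^*_\red(\Gamma,A\otimes\Cu_2^{\otimes\Gamma})\bigr)=0
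\]
(Theorem~\ref{thm-cuntz}).
\item Every infinite $\Gamma$ has a \emph{free and minimal} action on the Cantor set $X$, with an invariant probability measure, such that for every $A$ the conjecture for $A$ is equivalent to the conjecture for $A\otimes C(X)$ (Theorem~\ref{thm-minimal}). So the conjecture for a group is equivalent to the conjecture for a principal groupoid.
\end{enumerate}

We do not prove the conjecture for all actions of higher rank groups. Our arguments take place in $\KK_G$-theory, and so they apply equally to full crossed products, where property (T) makes the conjecture false. They cannot settle the general case by themselves.

Several ingredients are borrowed. For discrete $S$ the map from right to left in \eqref{eq-intro} is the discretisation class of \cite{CEL}. That class is defined for any semilattice, and Li and Miller \cite{LM} have shown that for exact groups the resulting formula, for all semilattices and all coefficients, is equivalent to the conjecture with coefficients. Our inverse uses Clifford multiplication by an almost invariant vector, as in \cite{KS}, and slowly growing weights, as in \cite{HK}. The idea of treating the full shift as an interval comes from the work of Poirier and Salo in symbolic dynamics \cite{PS}. What is new is that $\KK$-theory, modulo proper algebras, is invariant under homotopies along this interval.

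\section{Basic KK-Theory}

In this section we shall record the facts about Kasparov's theory that will be used later. Groups and spaces are locally compact, Hausdorff and second countable. Coefficient $C^*$-algebras are separable, and tensor products are minimal. We write the Kasparov product as composition. As in \cite{BH} we abbreviate $C_0(X)$ to $X$ inside $\KK_G$, and we put
\[
\K_G(A)=\K_*(C^*_\red(G,A)).
\]

\subsection{Working Modulo Proper Algebras}

The category $\KK_G$ is triangulated and has countable direct sums. Tensor product with a $G$-algebra preserves triangles and sums. An extension that has an equivariant, completely positive and contractive section gives an exact triangle. See \cite{MN}. Denote by $\Prop$ the localizing subcategory generated by the algebras induced from compact subgroups.

\begin{theorem}[Meyer and Nest \cite{MN}]\label{thm-mn}
\leavevmode
\begin{enumerate}
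\item[\rm(a)] There is an exact triangle $P\to\C\to N$, unique up to isomorphism, in which $P\in\Prop$ and $N$ is $\KK_H$-equivalent to zero for every compact subgroup $H$.
\item[\rm(b)] An algebra $A$ belongs to $\Prop$ if and only if $A\otimes N\cong0$. Proper algebras belong to $\Prop$. If $G$ is discrete, then so do algebras induced from amenable subgroups \textup(this uses \cite{HK}\textup).
\item[\rm(c)] The assembly map with coefficients in $A$ is isomorphic to $\K_G(A\otimes P)\to\K_G(A)$. So the conjecture holds for $A$ if and only if $\K_G(A\otimes N)=0$.
\item[\rm(d)] Let $A=\varinjlim A_n$. Suppose there are equivariant completely positive contractions $A\to A_n$ whose compositions with $A_n\to A$ converge pointwise to the identity. Then $A$ is the homotopy colimit of the $A_n$.
\end{enumerate}
\end{theorem}

The morphism $P\to\C$ is called the \emph{Dirac morphism}.

\begin{definition}
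A class in $\KK_G(A,B)$ is a \emph{$\Prop$-equivalence} if it becomes invertible after tensoring with $N$, or equivalently if its cone belongs to $\Prop$.
\end{definition}

In the situation of (d), if every map $A_n\to A_{n+1}$ is a $\Prop$-equivalence, then so is every map $A_n\to A$. From (c) we obtain:

\begin{lemma}\label{lem-transfer}
If $\C\to B$ is a $\Prop$-equivalence, then for every $G$-algebra $A$ the conjecture holds for $A\otimes B$ if and only if it holds for $A$. \qed
\end{lemma}

\subsection{Unbounded Operators}

We shall use the following theorem of Baaj and Julg \cite{BJ}. Let $\partial$ be a regular self-adjoint operator with compact resolvent on a Hilbert module. Suppose that an adjointable operator $a$ and its adjoint preserve a core for $\partial$, and have bounded commutators with $\partial$ there. Then $a$ commutes with $\partial(1+\partial^2)^{-1/2}$ modulo compact operators.

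In our examples $\partial$ will have no nonzero spectrum in $(-1,1)$. So the same conclusion holds for $\operatorname{sign}(\partial)$, which differs from $\partial(1+\partial^2)^{-1/2}$ by a compact operator.

\section{Cluster Expansion}\label{sec-cluster}

Let $G$ be any group and let $S$ be a $G$-space. A function $f$ on the subsets of a finite set satisfies the M\"obius inversion formula
\[
f(\omega)=\sum_{F\subseteq\omega}\ \sum_{J\subseteq F}(-1)^{\#J}f(F\setminus J).
\]
Our aim is to give this formula a meaning in $\KK_G$-theory when $\omega$ is an infinite subset of $S$.

\subsection{Hereditary Spaces}

Fix an open neighborhood $U$ of the diagonal in $S\times S$. A subset $\omega\subseteq S$ is \emph{separated} if no pair of distinct points of $\omega$ lies in $U$. An open set $V$ is \emph{small} if $V\times V\subseteq U$. A separated set has at most one point in each small set. So the number of its points in a given compact set is bounded independently of $\omega$.

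Give the set of separated sets the coarsest topology for which the functions
\[
f_\varphi(\omega)=\sum_{x\in\omega}\varphi(x)\qquad(\varphi\in C_c(S))
\]
are continuous. It is compact and metrizable, since a vague limit of counting measures of separated sets is again one. The functions $f_\varphi$ and the constants generate a dense subalgebra of the continuous functions. Each function in this subalgebra is \emph{local}: it depends only on $\omega\cap L$, for some compact $L\subseteq S$.

\begin{definition}
A \emph{hereditary space} over $S$ is a nonempty, closed, $G$-invariant set $Y$ of separated sets such that every subset of a member of $Y$ belongs to $Y$. We denote by $Y_k$ the set of $k$-point members of $Y$, topologized as a subspace of the $k$th symmetric power of $S$. We denote by $Y_\fin$ the topological disjoint union of the $Y_k$ for $k\ge0$. Removing the empty set from $Y$ and from $Y_\fin$ gives spaces $Y^\circ$ and $Y_\fin^\circ$.
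\end{definition}

\begin{example}\label{ex-hardcore}
Let $G$ be a Lie group and let $S$ be $G$, or its quotient by a compact subgroup, with an invariant Riemannian metric. The subsets whose points are at mutual distance at least $r$ form a hereditary space. So does the closure of the set of all subsets of translates of any one such set.
\end{example}

\begin{example}
If $S$ is discrete and $U$ is the diagonal, then the full shift $2^S$ is a hereditary space. Replacing $S$ by $S\times X$, and allowing at most one point over each element of $S$, we obtain the Bernoulli shift whose base is the one-point compactification of $X$.
\end{example}

Fix a hereditary space $Y$ for the rest of the section.

\subsection{Weights and Koszul Complexes}

\begin{lemma}
There is a continuous proper function $\lambda\colon S\to[1,\infty)$ such that $\lambda(gx)-\lambda(x)$ is bounded on $C\times S$ for every compact $C\subseteq G$.
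\end{lemma}

\begin{proof}
Choose an increasing sequence of compact symmetric neighborhoods $C_n$ of the identity whose interiors cover $G$. Choose compact sets $L_n$, for $n\geq 1$, that cover $S$ and satisfy $C_nL_n\subseteq\operatorname{int}L_{n+1}$. Let $\psi_n\colon S\to[0,1]$ be continuous, equal to $0$ on $L_n$ and equal to $1$ off $L_{n+1}$. Put $\lambda=1+\sum\psi_n$.

On $L_{n+1}\setminus L_n$ we have $n\le\lambda\le n+1$. If $x$ is in this set and $g\in C_m$, with $m<n$, then $gx\in L_{n+2}\setminus L_{n-1}$, and so $|\lambda(gx)-\lambda(x)|\le2$. The remaining pairs in $C_m\times S$ form a compact set.
\end{proof}

Fix such a function. For $F\in Y_\fin$ define
\[
|F|_\lambda=\Bigl(\sum_{x\in F}\lambda(x)^2\Bigr)^{1/2}\qquad\text{and}\qquad v_F=\frac{\lambda|_F}{|F|_\lambda}\in\ell^2(F),
\]
with $v_\emptyset=0$. The function $F\mapsto|F|_\lambda$ is continuous and proper on $Y_\fin$.

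\begin{lemma}\label{lem-slow}
As $F\to\infty$ in $Y_\fin$,
\begin{enumerate}
\item[\rm(a)] the restriction of $v_F$ to any given compact subset of $S$ tends to zero in norm, and
\item[\rm(b)] $\|g\cdot v_{g^{-1}F}-v_F\|\to0$, uniformly for $g$ in compact subsets of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n_t$ bound the number of points of a separated set at which $\lambda\le t$. The restriction of $v_F$ to these points has norm at most $t\,n_t^{1/2}/|F|_\lambda$, which proves (a). If $b$ bounds $|\lambda(g^{-1}x)-\lambda(x)|$, then the norm in (b) is at most $2b\,(\#F)^{1/2}/|F|_\lambda$. This tends to zero, because $\#F\le n_t+|F|_\lambda^2/t^2$ for every $t$.
\end{proof}

The exterior algebras $\wdg\ell^2(F)$ form a $\Z/2$-graded, $G$-equivariant Hermitian bundle over $Y_\fin$. For a real vector $w\in\ell^2(F)$, let $c(w)$ be the sum of exterior multiplication by $w$ and its adjoint. It is odd and self-adjoint, and $c(w)^2=\|w\|^2$. Every cycle below will be a direct sum of such exterior algebras, equipped with the operators $c(v_F)$.

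\begin{remark}[Straightening]\label{rem-straight}
For $F\ne\emptyset$ and $t\in[0,1]$, let $v_F^t$ be the normalization of
\[
(1-t)\,v_F+t\,(\#F)^{-1/2}\,1_F .
\]
This vector has norm at least $1/\sqrt2$, since both terms are nonnegative. So $v^t_F$ satisfies Lemma~\ref{lem-slow}(b) uniformly in $t$, and at $t=1$ it is exactly equivariant. Suppose that in one of our cycles the algebra acts by a scalar on each exterior algebra. Then the operators $c(v^t_F)$ give a homotopy from the sum of the terms with $F\neq\emptyset$ to a degenerate cycle. So those terms may be discarded.
\end{remark}

\subsection{The Zeta and M\"obius Classes}

Form the closed subspace
\[
E=\{\,(\omega,F)\in Y\times Y_\fin: F\subseteq\omega\,\}.
\]
The projection $E\to Y_\fin$ is proper. The projection $E\to Y$ is a local homeomorphism. Indeed if $V_1,\dots,V_k$ are disjoint small sets, then the configurations that meet all of them form an open set, on which the points $\omega\cap V_i$ vary continuously.

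Let $\ell^2(E)$ be the Hilbert $C(Y)$-module obtained by completing $C_c(E)$ in the inner product given by summation over the fibers of $E\to Y$. The algebra $C_0(Y_\fin)$ acts on it by compact operators. Taking the zero operator, we obtain a class
\[
\zeta\in\KK_G(Y_\fin,Y).
\]
It is pullback to $E$, followed by the wrong-way map to $Y$.

In the other direction, consider the module of sections of $\wdg\ell^2(F)$ that vanish at infinity on $Y_\fin$. For $J\subseteq F$ let $|F,J\rangle\in\wdg\ell^2(F)$ be the wedge product of the basis vectors $\delta_x$ with $x\in J$. Its sign depends only on an ordering of $J$, and will not matter. Let $C(Y)$ act by
\[
f\cdot|F,J\rangle=f(F\setminus J)\,|F,J\rangle ,
\]
and let $T$ act in the fiber over $F$ as $c(v_F)$.

\begin{lemma}
These data define a class $\mu\in\KK_G(Y,Y_\fin)$.
\end{lemma}

\begin{proof}
The compact operators on the module are the continuous bundle endomorphisms that vanish at infinity. The operator $1-T^2$ is supported on the point $Y_0$. If $f$ depends only on $\omega\cap L$, then $f$ commutes with $c(w)$ whenever $w$ vanishes on $L$. So $[T,f]$ is compact by Lemma~\ref{lem-slow}(a). By Lemma~\ref{lem-slow}(b), the operator $g(T)-T$ is compact and depends norm-continuously on $g$.
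\end{proof}

\subsection{Cluster Expansion in KK-Theory}

\begin{theorem}[Cluster Expansion]\label{thm-cluster}
For every group $G$, every $G$-space $S$ and every hereditary space $Y$ over $S$,
\begin{equation}\label{eq-first}
\zeta\circ\mu=\Id\in\KK_G(Y,Y)
\end{equation}
and
\begin{equation}\label{eq-second}
\mu\circ\zeta=\Id\in\KK_G(Y_\fin,Y_\fin).
\end{equation}
\end{theorem}

\begin{proof}
Since $C_0(Y_\fin)$ acts on $\ell^2(E)$ by compact operators, the product in \eqref{eq-first} is represented by the tensor product module $\E$ with the operator $T\otimes1$. The module $\E$ is the completion of the space $\E_c$ of compactly supported continuous sections of $\wdg\ell^2(F)$ over $E$. Its fiber at $\omega\in Y$ is
\[
\E_\omega=\bigoplus_{F\subseteq\omega\text{ finite}}\wdg\ell^2(F).
\]
We shall keep the module, the $G$-action and the operator fixed, and deform the action of $C(Y)$.

For $x\in\omega$ and $\theta\in[0,\pi/2]$ define an even projection $p_x^\theta$ on $\E_\omega$ as follows. It annihilates $|F,J\rangle$ if $x\in J$. If $x\notin F$, then on the plane spanned by $|F,J\rangle$ and $|F\cup\{x\},J\rangle$ it is the projection onto
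\[
\sin\theta\,|F,J\rangle+\cos\theta\,|F\cup\{x\},J\rangle .
\]
These projections commute with one another as $x$ varies, and so they define a unital representation of $C(2^\omega)$. Because $Y$ is hereditary there is a continuous inclusion $2^\omega\to Y$. By composition we obtain representations $\pi^\theta_\omega$ of $C(Y)$ on $\E_\omega$. They are compatible with the action of $G$, and
\[
\pi^\theta_\omega(f_\varphi)=\sum_{x\in\omega}\varphi(x)\,p^\theta_x .
\]
These operators preserve the compactly supported continuous sections over $E\times[0,\pi/2]$. To see this, use a partition of unity to reduce to the case where $\varphi$ is supported in a small set, so that the sum has at most one term. The $f_\varphi$ generate $C(Y)$, and so we obtain an equivariant representation $\pi$ of $C(Y)$ on $\E\otimes C[0,\pi/2]$.

Next we check that $\pi$ commutes with $T\otimes1$ modulo compact operators. Let $d_x$ act on the summand $\wdg\ell^2(F)$ as $c(\delta_x)$ if $x\in F$, and as zero otherwise. Put
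\[
\partial=\sum_{x\in\omega}\lambda(x)\,d_x=\bigoplus_F c(\lambda|_F).
\]
The square of this operator is multiplication by $|F|^2_\lambda$, which is a proper function on $E$. So its closure from $\E_c$ is regular and self-adjoint with compact resolvent, and its sign is $T\otimes 1$. If $y\ne x$, then $d_y$ commutes with $p^\theta_x$. Therefore
\[
[\partial,\pi^\theta_\omega(f_\varphi)]=\sum_{x\in\omega}\lambda(x)\varphi(x)\,[d_x,p^\theta_x],
\]
which is bounded uniformly in $\omega$ and $\theta$. By the theorem of Baaj and Julg, applied over $C(Y\times[0,\pi/2])$, we have a homotopy of cycles.

At its two ends we have
\[
\pi^0_\omega(f)\,|F,J\rangle=f(F\setminus J)\,|F,J\rangle\qquad\text{and}\qquad
\pi^{\pi/2}_\omega(f)\,|F,J\rangle=f(\omega\setminus F)\,|F,J\rangle .
\]
The first is the action in the cycle for $\zeta\circ\mu$. The second is scalar on each exterior algebra, so by straightening we may discard all terms except the one with $F=\emptyset$. That term is the identity cycle. This proves \eqref{eq-first}.

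For \eqref{eq-second}, the tensor product module consists of the sections of the bundle over $Y_\fin$ whose fiber at $F$ is
\[
\bigoplus_{J\subseteq F}\ \bigoplus_{I\subseteq F\setminus J}\C\,|F,J\rangle=\bigoplus_{I\subseteq F}\wdg\ell^2(F\setminus I).
\]
A function $\psi\in C_0(Y_\fin)$ acts on the summand labeled $I$ as the scalar $\psi(I)$. Let $T'=\bigoplus_I c(v_{F\setminus I})$. If $I$ stays in a compact set and $F\to\infty$, then $F\setminus I\to\infty$. So $T'$ defines a cycle, by Lemma~\ref{lem-slow}(b).

We claim that this cycle is the Kasparov product. The operator in $\zeta$ is zero, and so only the connection condition needs to be checked. It suffices to check it for elements of $\ell^2(E)$ of the form $\xi(\omega,I)=\psi(I)f(\omega)$, with $\psi$ compactly supported and $f$ local, since these span a dense subspace. Choose a compact $L\subseteq S$ that contains every $I$ in the support of $\psi$, and such that $f$ depends only on $\omega\cap L$. Tensoring with $\xi$ is the bundle map $t_\xi$ whose $I$-component is the action of $f$, followed by $\psi(I)$ times the orthogonal projection
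\[
\wdg\ell^2(F)\longrightarrow\wdg\ell^2(F\setminus I).
\]
It commutes with $c(w)$ whenever $w$ vanishes on $L$. By Lemma~\ref{lem-slow}(a), for $I\subseteq L$ both $v_F$ and $v_{F\setminus I}$ differ from the restriction of $v_F$ to $F\setminus L$ by vectors that tend uniformly to zero as $F\to\infty$. So $T't_\xi-t_\xi T$ is compact, as required.

By straightening we may discard the summands with $I\ne F$. What remains is the identity cycle.
\end{proof}

The restriction of $\zeta$ to $Y_0=\pt$ is the unit map $\C\to C(Y)$. Evaluation at the empty set splits this map, and its cone is therefore $C_0(Y^\circ)$. Hence:

\begin{corollary}\label{cor-cone}
The cone of $\C\to C(Y)$, the algebra $C_0(Y^\circ)$ and the algebra $C_0(Y^\circ_\fin)$ are $\KK_G$-equivalent to one another. \qed
\end{corollary}

\section{Noncommutative Bernoulli Shifts}

In this section $\Gamma$ is a countable group and $S$ is a countable $\Gamma$-set with amenable stabilizers. The stabilizer of a nonempty finite subset of $S$ is then amenable too.

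Suppose given nonzero unital $C^*$-algebras $D_x$, for $x\in S$, and isomorphisms $D_x\to D_{gx}$ that form an action of $\Gamma$. Assume that the stabilizer of $x$ acts on $D_x$ through a finite group. The main example is $S=\Gamma$, with all $D_x$ equal to one algebra $D$. Put $\bD=\bigotimes_{x\in S}D_x$. We shall prove:

\begin{theorem}\label{thm-bernoulli}
The unit map $\C\to\bD$ is a $\Prop$-equivalence in $\KK_\Gamma$.
\end{theorem}

\subsection{The Full Shift as an Interval}

\begin{lemma}\label{lem-flip}
Let $A$ be a unital $\Gamma$-algebra, with unit map $\eta\colon\C\to A$. Suppose that
\begin{enumerate}
\item[\rm(a)] there is an equivariant homomorphism $A\to C(2^S)\otimes A\otimes A$ whose values at the points $\emptyset$ and $S$ of $2^S$ are $a\mapsto a\otimes1$ and $a\mapsto1\otimes a$, and
\item[\rm(b)] there is a class $r\in\KK_\Gamma(A,B)$, for some $B$, such that $r\circ\eta$ is a $\Prop$-equivalence.
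\end{enumerate}
Then $\eta$ is a $\Prop$-equivalence.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor-cone}, the cone of $\C\to C(2^S)$ is equivalent to a direct sum of algebras induced from amenable subgroups. So this map is a $\Prop$-equivalence. Evaluations at $\emptyset$ and at $S$ are both left inverse to it, and so they agree after tensoring with $N$. It follows from (a) that
\[
\Id_A\otimes\,\eta\otimes\Id_N=\eta\otimes\Id_A\otimes\Id_N\ \colon\ A\otimes N\longrightarrow A\otimes A\otimes N .
\]
By (b), the class $\eta\otimes\Id_N$ has a left inverse $\rho\in\KK_\Gamma(A\otimes N,N)$. Compose both sides of the display with $\Id_A\otimes\rho$. The left side becomes the identity, and the right side becomes $(\eta\otimes\Id_N)\circ\rho$. So $\rho$ is a right inverse too.
\end{proof}

Condition (a) holds for $\bD$: take the tensor product of the maps
\[
D_x\longrightarrow C(\{0,1\})\otimes D_x\otimes D_x,\qquad a\longmapsto(a\otimes1,\,1\otimes a).
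\]
Condition (b) needs more work. The unit of $\bD$ may be zero in $\K$-theory, and so we cannot expect to take $B=\C$.

\subsection{An Algebra of Finite Excitations}

Choose a $\Gamma$-invariant family of states on the algebras $D_x$. Let $\mathcal H_x$ be the associated GNS spaces, with cyclic vectors $\Omega_x$, and put $V_x=\mathcal H_x\otimes\ell^2(\N)$. Let $s_x$ be the isometry of $V_x$ that is the unilateral shift on $\Omega_x\otimes\ell^2(\N)$ and the identity on the orthogonal complement. Then $e_x=1-s_xs_x^*$ is a projection of rank one.

Let $Q_x$ be the full unital free product of $D_x$ with the algebra generated by a universal unitary $z$. Represent it on $V_x\oplus V_x$ by
\[
a\longmapsto\begin{pmatrix}a&0\\0&a\end{pmatrix}\qquad\text{and}\qquad
z\longmapsto\begin{pmatrix}s_x&e_x\\0&s_x^*\end{pmatrix}.
\]
Compression to the first summand is a unital completely positive map $\sigma_x$ that is multiplicative modulo compact operators. So
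\[
R_x=\{\,(\sigma_x(q)+k,\,q): q\in Q_x,\ k\in\Cpt(V_x)\,\}
\]
is a separable unital $C^*$-algebra. It is an extension of $Q_x$ by $\Cpt(V_x)$, with a unital completely positive section. It contains a unital copy of $D_x$. It also contains the isometry $(s_x,z)$ and the projection $(e_x,0)$, which we shall continue to call $s_x$ and $e_x$. The group $\Gamma$ permutes all of these data.

\begin{definition}
Denote by $\bR$ the direct limit of the algebras $\bigotimes_{x\in F}R_x$, over the finite subsets $F\subseteq S$, under the maps that insert $e_x$ at each new site $x$.
\end{definition}

The unital infinite tensor product of the $R_x$ acts on $\bR$ by multipliers. The projections
\[
\epsilon_F=\prod_{x\in F}(1-e_x)\prod_{x\notin F}e_x\in\bR
\]
are mutually orthogonal, and their finite sums form an approximate unit.

\begin{proposition}\label{prop-R}
The map $j\colon\C\to\bR$ that sends $1$ to $\epsilon_\emptyset$ is a $\Prop$-equivalence.
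\end{proposition}

\begin{proof}
For finite $F$ let $\mathcal V_F$ be the tensor product of the spaces $V_y$, for $y\notin F$, taken with respect to the unit vectors $\Omega_y\otimes\delta_0$ in the ranges of the $e_y$. Then
\[
\bR(F)=\Bigl(\bigotimes_{x\in F}R_x\Bigr)\otimes\Cpt(\mathcal V_F)
\]
is an ideal in $\bR$, and $\bR(F)\bR(F')\subseteq\bR(F\cap F')$. Let $\bR_k$ be the closed sum of the $\bR(F)$ with $\#F\le k$. The first of these ideals is $\bR_0=\Cpt(\mathcal V_\emptyset)$, and $\C\to\bR_0$ is a $\KK_\Gamma$-equivalence. Compression by the invariant multiplier $\sum_{\#F\le k}\epsilon_F$ maps $\bR$ into $\bR_k$, and these compressions converge pointwise to the identity. By Theorem~\ref{thm-mn}(d) it suffices to show that each inclusion $\bR_{k-1}\to\bR_k$ is a $\Prop$-equivalence.

Let $\#F=k\ge1$. Applying the quotient maps $R_x\to Q_x$ at the sites of $F$ gives a homomorphism $\theta_F$ on $\bR$. It annihilates $\bR(F')$ unless $F'\supseteq F$, and it maps $\bR(F)$ onto
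\[
B_F=\Bigl(\bigotimes_{x\in F}Q_x\Bigr)\otimes\Cpt(\mathcal V_F).
\]
The tensor product of the sections is a completely positive contractive section $\sigma_F\colon B_F\to\bR(F)$. For $a\in\bR(F)$ we have $a-\sigma_F\theta_F(a)\in\bR_{k-1}$, as one checks on elementary tensors. Therefore
\[
\bR_k/\bR_{k-1}\cong\bigoplus_{\#F=k}B_F .
\]
This is a direct sum of algebras induced from amenable subgroups, so it belongs to $\Prop$. It remains to find an equivariant completely positive contractive section of the whole quotient. We shall do so by compressing the $\sigma_F$ so that their ranges become orthogonal.

The stabilizer of $x$ acts on $V_x$ through a finite group. So there is a $\Gamma$-invariant family of finite-rank projections
\[
0=f_x^{-1}\le e_x=f_x^0\le f_x^1\le\cdots
\]
increasing strongly to the identity on $V_x$. Let $\Pi_F$ be the sum, over all finitely supported functions $n\colon S\setminus F\to\{0,1,2,\dots\}$, of the projections
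\begin{equation}\label{eq-levels}
\prod_{x\in F}\bigl(1-f_x^{\max n}\bigr)\prod_{y\notin F}\bigl(f_y^{n(y)}-f_y^{n(y)-1}\bigr)\in\bR(F).
\end{equation}
(If $F=S$, take $\max n=0$.) The sum converges strictly to a multiplier of $\bR(F)$, and $\theta_F$ maps it to the identity multiplier of $B_F$.

Suppose that $F'\ne F$ also has $k$ elements, and pick $x\in F\setminus F'$ and $y\in F'\setminus F$. If the projections \eqref{eq-levels} for $(F,n)$ and $(F',n')$ had a nonzero product, then we would have
\[
n'(x)>\max n\ge n(y)>\max n'\ge n'(x),
\]
which is absurd. So the algebras $\Pi_F\bR(F)\Pi_F$ are mutually orthogonal. The map
\[
(b_F)\longmapsto\sum_F\Pi_F\,\sigma_F(b_F)\,\Pi_F
\]
is the required section.
\end{proof}

\subsection{A Left Inverse for the Unit}

The following result supplies condition (b) of Lemma~\ref{lem-flip}, and so completes the proof of Theorem~\ref{thm-bernoulli}.

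\begin{proposition}
There is a class $r\in\KK_\Gamma(\bD,\bR)$ whose composition with the unit map is $j$.
\end{proposition}

\begin{proof}
For finite $J\subseteq S$ let $\delta_J\in\wdg\ell^2(S)$ be the wedge product of the $\delta_x$ with $x\in J$, and put $s_J=\prod_{x\in J}s_x$. This is an isometry in the multiplier algebra of $\bR$, with range projection $\sum_{F\supseteq J}\epsilon_F$. So inside the graded equivariant Hilbert module $\wdg\ell^2(S)\otimes\bR$ we may define
\begin{equation}\label{eq-two-sums}
\E=\bigoplus_J\C\delta_J\otimes s_J\bR=\bigoplus_F\wdg\ell^2(F)\otimes\epsilon_F\bR .
\end{equation}
Using the first decomposition, let $a\in\bD$ act on the summand labeled $J$ as $s_Jas_J^*$. This is a unital equivariant representation $\pi$. Using the second, and the weights of Section~\ref{sec-cluster} for the space $2^S$, put
\[
\partial=\bigoplus_Fc(\lambda|_F)\otimes1=\sum_{y\in S}\lambda(y)\,d_y,\qquad\text{where}\quad d_y=c(\delta_y)\otimes(1-e_y).
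\]
Each summand in the second decomposition is finitely generated and projective, and $\partial^2$ acts on it as $|F|_\lambda^2$. So $\partial$ has compact resolvent. Its sign is $\bigoplus_Fc(v_F)\otimes1$, which is $\Gamma$-invariant modulo compact operators by Lemma~\ref{lem-slow}(b).

Let $a\in D_x$, and let $n_x$ be the projection onto the span of the $\delta_J$ with $x\in J$. Then $\pi(a)$ is the restriction to $\E$ of
\[
(1-n_x)\otimes a+n_x\otimes s_xas_x^* .
\]
This operator changes $F$ at most by inserting or deleting $x$, so it preserves the algebraic direct sum on the right of \eqref{eq-two-sums}. It commutes with $d_y$ for $y\ne x$, so its commutator with $\partial$ is bounded. By the theorem of Baaj and Julg, $(\E,\pi,\operatorname{sign}\partial)$ is a cycle.

If we restrict $\pi$ to the scalars, then by straightening we may discard every term except $F=\emptyset$. That term is the module $\epsilon_\emptyset\bR$, which represents $j$.
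\end{proof}

\section{The Baum--Connes Conjecture}

We shall now apply the two theorems, first to prove cases of the conjecture, and then to reformulate it.

\subsection{Lie Groups and the Weyl Character Formula}\label{sec-lie}

\begin{theorem}\label{thm-lie}
Let $G$ be any group, let $Y$ be a hereditary space over a proper $G$-space, and let $A$ be any $G$-algebra.
\begin{enumerate}
\item[\rm(a)] The conjecture holds for $A\otimes C_0(Y^\circ)$.
\item[\rm(b)] The conjecture holds for $A\otimes C(Y)$ if and only if it holds for $A$.
\item[\rm(c)] If $G$ is a connected Lie group, then the conjecture holds for $C(Y)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The members of a compact subset of $Y^\circ_\fin$ are nonempty subsets of one compact subset of $S$. So $Y^\circ_\fin$ is a proper $G$-space. By Corollary~\ref{cor-cone}, the algebra $C_0(Y^\circ)$ belongs to $\Prop$ and the unit map $\C\to C(Y)$ is a $\Prop$-equivalence. This proves (a) and (b). Part (c) follows from (b), because connected Lie groups satisfy the conjecture without coefficients \cite{CEN}.
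\end{proof}

Let $G$ be a linear connected real reductive group with maximal compact subgroup $K$. Let $\Flags$ and $W$ be the flag variety and the Weyl group of its complexified Lie algebra. Block and Higson \cite[Secs.~3.3 and 4.4]{BH} define localization, global sections and intertwining classes
\[
\Loc\in\KK_K(\pt,\Flags),\qquad\Sec\in\KK_K(\Flags,\pt),\qquad I_w\in\KK_K(\Flags,\Flags),
\]
and they prove the Weyl character formula in the form
\begin{equation}\label{eq-weyl}
\Sec\circ\Loc=|W|\cdot\Id\qquad\text{and}\qquad\Loc\circ\Sec=\sum_{w\in W}I_w .
\end{equation}

\begin{corollary}
Let $Y$ be a hereditary space over a proper $G$-space, let $X$ be any $G$-space, and put $Z=X\times Y^\circ$. The products of the above classes with the identity of $Z$ lift uniquely to Kasparov's groups
\[
\KK_G(Z,\Flags\times Z),\qquad\KK_G(\Flags\times Z,Z),\qquad\KK_G(\Flags\times Z,\Flags\times Z),
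\]
and the lifts satisfy \eqref{eq-weyl}.
\end{corollary}

\begin{proof}
Kasparov proved that restriction maps $\gamma\cdot\KK_G(A,B)$ isomorphically onto $\KK_K(A,B)$, and that his element $\gamma$ acts as the identity on proper algebras \cite[Sec.~5]{Kas}. By Corollary~\ref{cor-cone}, both $Z$ and $\Flags\times Z$ are $\KK_G$-equivalent to proper spaces. So restriction is an isomorphism on all the groups involved, and it is compatible with products.
\end{proof}

\begin{remark}
Take $S=G$ in Example~\ref{ex-hardcore}. Then $Y^\circ$ has compact orbits whose stabilizers are lattices. If $G$ is noncompact and has property (T), then the action is not a-T-menable, and $\gamma$ is not the identity on these orbits. There is no contradiction, since the homotopy in Theorem~\ref{thm-cluster} is not $C(Y)$-linear and does not restrict to arbitrary closed invariant subsets. For the same reason Theorem~\ref{thm-lie} does not imply the conjecture for lattices.
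\end{remark}

\subsection{Wreath Products}

From now on $\Gamma$ is a countable group. Recall that $H\wr\Gamma=(\bigoplus_\Gamma H)\rtimes\Gamma$.

\begin{theorem}\label{thm-wreath}
Let $H$ be a countable a-T-menable group. Then $H\wr\Gamma$ satisfies the Baum--Connes conjecture without coefficients if and only if $\Gamma$ does.
\end{theorem}

\begin{proof}
The inverse image in $H\wr\Gamma$ of a finite subgroup of $\Gamma$ is a-T-menable, and so it satisfies the conjecture \cite{HK}. Under this hypothesis, the extension theorem \cite[Thm.~2.1]{CEO} asserts that the conjecture for $H\wr\Gamma$ is equivalent to the conjecture for $\Gamma$ with coefficients in
\[
C^*_\red\bigl(\textstyle\bigoplus_\Gamma H\bigr)=C^*_\red(H)^{\otimes\Gamma}.
\]
Now apply Theorem~\ref{thm-bernoulli} and Lemma~\ref{lem-transfer}.
\end{proof}

\begin{example}
Let $\Gamma$ be a cocompact lattice in $SL(3,\R)$, $SL(3,\C)$ or $SL(3,\mathbb Q_p)$. It satisfies the conjecture without coefficients \cite{Laf02}, and therefore so does $\Z\wr\Gamma$. If $\Gamma$ is torsion-free, it follows that $C^*_\red(\Z\wr\Gamma)$ has no nontrivial projections. The group $\Z\wr\Gamma$ is not a-T-menable, since it contains $\Gamma$. It does not have rapid decay, since it contains $\Z\wr\Z$.
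\end{example}

We can also remove the Baum--Connes hypothesis from \cite[Thm.~B]{CEKN}, for the ordinary Bernoulli shift.

\begin{corollary}
Let $D$ be a unital $C^*$-algebra, and suppose that the unit map extends to a $\KK$-equivalence $\C\oplus B\to D$. Then for every countable group $\Gamma$,
\[
\K_\Gamma(D^{\otimes\Gamma})\cong\K_*(C^*_\red(\Gamma))\oplus\bigoplus_F\K_{\Gamma_F}(B^{\otimes F}).
\]
Here $F$ runs over representatives of the orbits of nonempty finite subsets of $\Gamma$, and $\Gamma_F$ is the stabilizer of $F$.
\end{corollary}

\begin{proof}
In \cite[Sec.~2]{CEKN} a class from $\bigoplus_{F\text{ finite}}B^{\otimes F}$ to $D^{\otimes\Gamma}$ is constructed for every $\Gamma$. It is the unit map on the summand $F=\emptyset$, and it induces isomorphisms in equivariant $\K$-theory for all finite subgroups. By the going-down principle \cite{CEO}, it induces an isomorphism between the domains of the assembly maps. It is a $\Prop$-equivalence by Theorem~\ref{thm-bernoulli}, since the sum of the other summands is proper. By Theorem~\ref{thm-mn}(c) and the five lemma it induces an isomorphism on $\K_\Gamma$. The formula follows from the induction isomorphism.
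\end{proof}

\subsection{Baum--Connes and the Cuntz Algebra}

The algebra $N$ of Theorem~\ref{thm-mn} is obtained in \cite{MN} from the Brown representability theorem. For discrete groups we can now write it down.

\begin{theorem}\label{thm-cuntz}
For every countable group $\Gamma$, the unit map $\C\to\Cu_2^{\otimes\Gamma}$ is isomorphic in $\KK_\Gamma$ to the map $\C\to N$. So for every $\Gamma$-algebra $A$ the assembly map fits into a long exact sequence
\[
\cdots\longrightarrow\K^{\mathrm{top}}_*(\Gamma,A)\longrightarrow\K_*(C^*_\red(\Gamma,A))\longrightarrow\K_*\bigl(C^*_\red(\Gamma,A\otimes\Cu_2^{\otimes\Gamma})\bigr)\longrightarrow\cdots .
\]
\end{theorem}

\begin{proof}
Let $H$ be a finite subgroup. Tensor powers over finite $H$-sets carry $\KK$-equivalences to $\KK_H$-equivalences; see \cite{Izu} and \cite[Lemma~2.4]{CEKN}. Since $\Cu_2$ is $\KK$-equivalent to zero, $\Cu_2^{\otimes H}$ is $\KK_H$-equivalent to zero. It is a tensor factor of the $H$-algebra $\Cu_2^{\otimes\Gamma}$, which is therefore $\KK_H$-equivalent to zero as well. By Theorem~\ref{thm-bernoulli}, the third term in the triangle of the unit map belongs to $\Prop$. So this triangle is the one characterized in Theorem~\ref{thm-mn}(a).
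\end{proof}

\begin{remark}
In the same way, $\C\to\Cu_\infty^{\otimes\Gamma}$ is a $\KK_\Gamma$-equivalence for every $\Gamma$. Szab\'o proved this for amenable groups \cite[Cor.~6.9]{Sza}. By his result the cone vanishes on finite subgroups, by ours it belongs to $\Prop$, and such an object is zero \cite{MN}.
\end{remark}

\subsection{Reduction to Free Minimal Actions}

Every infinite countable group has a free minimal action on the Cantor set with an invariant probability measure \cite{Ele}. We shall construct one that carries exactly the same obstruction to the conjecture as a point does. The marker argument in the proof is of a standard kind; what matters is that it can be carried out among spaces that are $\Prop$-equivalent to a point.

Let $\Sigma$ be a finite symmetric subset of $\Gamma\setminus\{e\}$. Call $x,y\in\Gamma$ \emph{adjacent} if $x^{-1}y\in\Sigma$. A \emph{coloring} is a function on $\Gamma$ that takes distinct values at adjacent points, and a \emph{partial coloring} is such a function on a subset of $\Gamma$. Denote by $\Col(\Sigma)$ the compact $\Gamma$-space of colorings with values in $\{0,\dots,\#\Sigma\}$.

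Given an auxiliary coloring $q$ with values in a fixed finite ordered set, any partial coloring $p$ with values in $\{0,\dots,\#\Sigma\}$ has a \emph{greedy extension} to a point of $\Col(\Sigma)$. To obtain it, run through the level sets of $q$ in order, and give each uncolored point the least color not yet used by its neighbors. The result depends continuously and equivariantly on $p$ and $q$.

\begin{lemma}\label{lem-col}
The space $\Col(\Sigma)$ has an invariant probability measure, and $\C\to C(\Col(\Sigma))$ is a $\Prop$-equivalence.
\end{lemma}

\begin{proof}
For $g\in\Sigma$ let $m_g$ be the order of $g$ if this is finite, and $2$ otherwise. Put
\[
Z_g=\{\,z\colon\Gamma\to\Z/m_g\ :\ z(xg)=z(x)+1\text{ for all }x\,\}\qquad\text{and}\qquad Z=\prod_{g\in\Sigma}Z_g .
\]
The space $Z$ is a product of nonempty finite sets indexed by $\bigsqcup_g\Gamma/\langle g\rangle$. So it has an invariant probability measure, and by Theorem~\ref{thm-bernoulli} the map $\C\to C(Z)$ is a $\Prop$-equivalence. Each point of $Z$ is a coloring with values in $\prod_g\Z/m_g$. Greedy extension of the empty partial coloring therefore gives an equivariant map $Z\to\Col(\Sigma)$. This provides the measure, and also condition (b) of Lemma~\ref{lem-flip}.

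For condition (a), with $S=\Gamma$, suppose given $c_0,c_1\in\Col(\Sigma)$ and $\omega\subseteq\Gamma$. Use $c_1$ on $\omega$ and $c_0$ off $\omega$. Erase the color of every point that agrees with one of its neighbors, and extend greedily with $q=c_0$. This is a continuous equivariant map, and it returns $c_0$ when $\omega=\emptyset$ and $c_1$ when $\omega=\Gamma$. Compare \cite{PS}.
\end{proof}

\begin{theorem}\label{thm-minimal}
Every infinite countable group $\Gamma$ has a free minimal action on the Cantor set $X$, with an invariant probability measure, for which $\C\to C(X)$ is a $\Prop$-equivalence. For every $\Gamma$-algebra $A$, the conjecture holds for $A$ if and only if it holds for $A\otimes C(X)$.
\end{theorem}

\begin{proof}
We shall choose sets $\Sigma_1\subseteq\Sigma_2\subseteq\cdots$ with union $\Gamma\setminus\{e\}$, put $X_n=\prod_{i\le n}\Col(\Sigma_i)$, and define equivariant maps
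\[
\phi_n\colon X_{n+1}=X_n\times\Col(\Sigma_{n+1})\longrightarrow X_n .
\]
The space $X$ will be the inverse limit. Along the way we choose finite sets $\mathcal A_n$ of characteristic functions of clopen subsets of $X_n$. We require that $\phi_n^*\mathcal A_n\subseteq\mathcal A_{n+1}$, and that the pullback of every clopen subset of every $X_m$ is eventually included.

Suppose that $X_n$ and $\mathcal A_n$ are given. The functions in $\mathcal A_n$ depend only on the coordinates in some finite set $F\subseteq\Gamma$. Finitely many patterns on $F$ occur in $X_n$. By placing translates of all of them far apart, we obtain an $n$-tuple $p$ of partial colorings with a common finite domain $B$. Put $B'=B(\Sigma_n\cup\{e\})$. Choose a finite set $\Theta\subseteq\Gamma$ with $\#\Theta\ge2^n\,\#F\,\#B'$, and let $\Sigma_{n+1}$ contain all nontrivial elements of $B'B'^{-1}$ and $\Theta^{-1}\Theta$.

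Given $c\in\Col(\Sigma_{n+1})$, run through its level sets in order, and select each point that has no previously selected $\Sigma_{n+1}$-neighbor. This gives a nonempty set $M(c)$ that depends continuously and equivariantly on $c$. The sets $mB'$, for $m\in M(c)$, are disjoint. Define $\phi_n(x,c)$ by erasing $x$ on each $mB'$, writing the translate of $p$ on $mB$, and extending greedily with $q=c$. This map has two properties.

First, the orbit of any point in its image contains every pattern on $F$ that occurs in $X_n$. So the orbit meets every nonempty set represented in $\mathcal A_n$.

Second, $M(c)$ meets $\Theta$ at most once. So for an invariant probability measure on $\Col(\Sigma_{n+1})$, a given point of $\Gamma$ lies in $M(c)$ with probability at most $1/\#\Theta$. For fixed $x$, the point $\phi_n(x,c)$ therefore differs from $x$ on $F$ with probability at most $2^{-n}$. Let $\psi_n\colon C(X_{n+1})\to C(X_n)$ be integration over the last factor. Then
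\begin{equation}\label{eq-approx}
\|\psi_n\phi_n^*f-f\|\le2^{-n}\qquad(f\in\mathcal A_n).
\end{equation}

By the first property $X$ is minimal. It is free because elements of $\Sigma_n$ have no fixed points on $\Col(\Sigma_n)$. Being infinite, minimal and totally disconnected, it is a Cantor set.

Let $f$ be a locally constant function on some $X_m$, and let $f_k$ be its pullback to $X_k$. By \eqref{eq-approx} the limit
\[
\Psi_n(f)=\lim_{k\to\infty}\psi_n\psi_{n+1}\cdots\psi_{k-1}(f_k)\in C(X_n)
\]
exists, and its norm is at most $\lim_k\|f_k\|$. So $\Psi_n$ defines an equivariant unital completely positive map $C(X)\to C(X_n)$. Composing it with an invariant state gives an invariant measure on $X$. By \eqref{eq-approx} again, $\|\Psi_n(f)-f_n\|\to0$, so Theorem~\ref{thm-mn}(d) applies. By Lemma~\ref{lem-col} each unit map $\C\to C(X_n)$ is a $\Prop$-equivalence. Hence so is each $\phi_n^*$, and therefore so is $\C\to C(X)$. The last assertion follows from Lemma~\ref{lem-transfer}.
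\end{proof}

In particular a countable group satisfies the conjecture for all its actions on spaces as soon as it does so for the free ones. In the other direction, each of the counterexamples to the conjecture without coefficients given in \cite{OAI,Yu} yields a counterexample that is a free, minimal, measure-preserving action on the Cantor set.

\end{document}
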